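\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{prop}{Proposition}[section]
\newtheorem{thm}[prop]{Theorem}
\newtheorem{lem}[prop]{Lemma}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\tT}{\widetilde{T}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\td}{\mathrm{td}}
\newcommand{\ch}{\mathrm{ch}}
\newcommand{\reg}{\mathrm{reg}}

\begin{document}

\title{An exceptional analogue of the generalised Kummer fourfold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a new deformation type of irreducible symplectic orbifolds of dimension four from $\Spin(8)$ instantons of charge one half on a flat torus. The example has forty singular points of type $\C^4/\pm1$, a simply connected smooth locus and Betti numbers $b_2=6$, $b_3=8$. We prove that none of its deformations is a terminalisation of a finite symplectic quotient of a compact K\"ahler symplectic manifold, of known deformation type or not.
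\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

A main reason for classifying symplectic automorphisms of hyperk\"ahler manifolds is the shortage of examples: terminalisations of symplectic quotients are again symplectic varieties. For generalised Kummer fourfolds the classification is due to Mongardi, Tari and Wandel (\cite{MTW}). The quotient construction goes back to Fujiki (\cite{Fuj83}) and has produced several dozen deformation types in dimension four (\cite{FM21}, \cite{Men22}, \cite{BGMM25}, \cite{Maz26}, \cite{DKPW26}). The other two sources of examples listed in \cite{BGMM25} are moduli spaces of sheaves and compactified Lagrangian fibrations; for the latter in dimension four see \cite{MT07} and \cite{KS26}.

In this article we construct an example which no classification of automorphisms of smooth manifolds can reach. By Yoshioka's work (\cite{Yos01}), manifolds of Kummer type arise from stable bundles on tori, that is, from instantons for groups of type $A$. We replace type $A$ by type $D_4$.

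\begin{thm}\label{thm:main}
There is an irreducible symplectic orbifold $X$ of dimension four whose singular locus consists of $40$ points of type $\C^4/\pm1$ and whose Betti numbers are
\[ b_2(X)=6,\qquad b_3(X)=8,\qquad b_4(X)=58. \]
Its product with a complex $2$-torus is a connected component of a moduli space of twisted $\Spin(8)$ instantons of charge $1/2$ on a flat torus $T$. There is a Hodge isometry $H^2(T,\Q)\cong H^2(X,\Q)$ for a suitable scaling of the Beauville--Bogomolov--Fujiki form.
\end{thm}

\begin{thm}\label{thm:noquot}
Let $X'$ be a K\"ahler locally trivial deformation of $X$. There is no bimeromorphic morphism $X'\to Y/\Gamma$ with $Y$ a compact K\"ahler holomorphic symplectic manifold and $\Gamma$ a finite group of symplectic automorphisms of $Y$.
\end{thm}

The singularities of $X$ are $\Q$-factorial and terminal, so we do not obtain a new smooth manifold. Like the generalised Kummer fourfold, $X$ has odd cohomology and non-trivial automorphisms acting trivially on $H^2$.

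The idea of looking for hyperk\"ahler spaces among principal bundles on tori is not new. Braam, Maciocia and Todorov (\cite{BMT92}) obtained K3 surfaces from $\mathrm{SO}(3)$ instantons. Bryan, Donagi and Leung (\cite{BDL01}) studied flat bundles for general groups, which lead to quotients of tori. Our point is that the centre of $\Spin(8)$ is not cyclic, and this allows a topological type with neither bubbling nor continuous automorphisms.

In Section \ref{sec:sing} we count the singular points using a quadratic form over $\mathbb{F}_2$. In Section \ref{sec:coh} we show that $c_2(X)$ is a polynomial in classes of degree two. The Betti numbers then follow by the methods of Guan (\cite{Gua01}), Fu--Menet (\cite{FM21}) and Beckmann--Song (\cite{BS22}). Theorem \ref{thm:noquot} is proved in Section \ref{sec:quot}.

\section{Preliminaries}

\subsection{Symplectic orbifolds}
An \emph{irreducible symplectic orbifold} is a compact K\"ahler orbifold, singular in codimension at least four, whose smooth locus is simply connected and has a unique holomorphic $2$-form up to scalars, this form being symplectic. Chern classes are taken in the orbifold sense.

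\begin{thm}[{\cite[Thm.\ 3.17, Lemma 4.6]{Men20}, \cite[Prop.\ 4.2]{FM21}; see \cite[Section 3]{BS22}}]\label{thm:fujiki}
Let $X$ be an irreducible symplectic orbifold of dimension four. There are a quadratic form $q$ of signature $(3,b_2-3)$ on $H^2(X,\R)$ and constants $c_X>0$ and $C_X$ such that
\[ \int_X\alpha^4=3c_Xq(\alpha)^2,\qquad \int_Xc_2\alpha^2=C_Xq(\alpha),\qquad \int_X(7c_2^2-4c_4)=\frac{5C_X^2}{c_X}. \]
\end{thm}

If a compact complex fourfold has $k$ singular points, all of type $\C^4/\pm1$, then the Riemann--Roch and Gauss--Bonnet formulas (\cite{Kaw79}, \cite[Section 2]{FM21}) read
\begin{equation}\label{eq:RR}
\chi(\mathcal{E})=\int\ch(\mathcal{E})\,\td+\frac1{32}\sum_{x\ \mathrm{singular}}\mathrm{tr}(-1\mid\mathcal{E}_x),\qquad \chi_{\mathrm{top}}=\int c_4+\frac k2,
\end{equation}
where $\mathcal{E}$ is an orbifold vector bundle.

We also use Campana's decomposition theorem (\cite{Cmp04}). A compact hyperk\"ahler orbifold has a finite orbifold cover which is a product of a torus and of orbifolds with holonomy $\mathrm{Sp}(m_i)$ and simply connected smooth locus.

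\subsection{Lattices}\label{ssec:lat}
Let $T=\R^4/\Lambda$ be an oriented torus and $L:=H^2(T,\Z)\cong U^{\oplus3}$. On $L/2L$ we have the quadratic form $\varepsilon(u):=u^2/2 \bmod 2$. Viewing $u$ as an alternating form on $\Lambda/2\Lambda$, we have $\varepsilon(u)=1$ exactly when $u$ is non-degenerate. There are $28$ such classes.

We fix an \emph{anisotropic plane}
\[ W=\{0,w_1,w_2,w_3\}\subset L/2L,\qquad \varepsilon(w_1)=\varepsilon(w_2)=\varepsilon(w_3)=1, \]
for instance the reduction of a sublattice $A_2\subset L$. Then $w_i\cdot w_j=1$ for $i\ne j$ and $L/2L=W\oplus W^\perp$. If $W^\perp$ contains $a$ classes with $\varepsilon=1$, then $a+3(16-a)=28$. Hence $a=10$.

A flat metric on $T$ is \emph{generic} if no non-zero class of $L\otimes\Q$ is anti-self-dual. The non-generic metrics form a countable union of submanifolds of codimension three. So generic metrics are dense, and any two are joined by a smooth path of generic metrics.

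\subsection{Moduli spaces}\label{ssec:mod}
Let $G$ be a compact simply connected simple group with centre $Z$, and let $w\in H^2(T,Z)$. Choose a central extension $\widetilde\Lambda$ of $\Lambda$ by $Z$ with commutator $w$. Following 't~Hooft (\cite{tH79}), a \emph{twisted $G$-bundle with flux $w$} is a $G$-bundle on $\R^4$ with an action of $\widetilde\Lambda$ which lifts the translations and in which $Z$ acts as the centre. It induces a $G/Z$-bundle on $T$ with obstruction class $w$. An \emph{instanton} is a twisted bundle with an invariant anti-self-dual connection.

The group $\R^4$ acts on isomorphism classes of instantons by translation, and $\Hom(\Lambda,Z)$ acts by \emph{twisting} the action of $\widetilde\Lambda$. Translation by $\lambda\in\Lambda$ has the same effect as twisting by $w(\lambda,\cdot)$. We only need $G=\SU(2)$ and $G=\Spin(8)$, where $2Z=0$. So translations give an action of
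\[ \tT:=\R^4/2\Lambda. \]

Let $P$ be the rational characteristic class of degree four which equals $c_2$ on every root subgroup $\SU(2)$. For $\Spin(8)$, with roots $\pm x_i\pm x_j$, it is $-\frac12\sum x_i^2$. The \emph{charge} is $\kappa:=\int P$. An instanton has $\kappa\geq0$, with equality only if it is flat.

On a closed oriented $4$-manifold, two $G/Z$-bundles with the same flux have charges differing by an integer, because $BG$ is $3$-connected and $P$ generates $H^4(BG,\Z)$. If the cohomology is torsion free, every flux is realised by a bundle reducing to a maximal torus. If moreover the intersection form is even, computing with this bundle gives
\begin{equation}\label{eq:charge}
\kappa\equiv\tfrac12\varepsilon(u)\quad\text{for }\SU(2),\qquad \kappa\equiv\tfrac12\,a\cdot b\quad\text{for }\Spin(8)\qquad\pmod{\Z}.
\end{equation}
Here $u$ is the flux in the first case, and $a,b$ are its components in a basis of $Z\cong(\Z/2)^2$ in the second. Indeed, in terms of integral lifts the torus bundles have charges $-u^2/4$ and $-(a^2+ab+b^2)/2$.

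We collect the standard facts that we need (\cite{AHS78}, \cite[Chapters 4--6]{DK90}, \cite{Ito88}, \cite{RS88}).

\begin{thm}\label{thm:gauge}
Let $M$ be the moduli space of instantons with a given flux and charge $\kappa<1$. Assume that all of them have finite automorphism group.
\begin{enumerate}
\item $M$ is a compact hyperk\"ahler orbifold of complex dimension $2h^\vee\kappa$, where $h^\vee$ is the dual Coxeter number. Translations and twists preserve the hyperk\"ahler structure.
\item Fix a complex structure on $T$ compatible with the metric and the orientation. There is a universal holomorphic adjoint orbibundle $\fg$ on $M\times T$. For the projection $p$ to $M$, the Kodaira--Spencer map is an isomorphism $\cT_M\cong Rp_*\fg[1]$. The local model of $M$ at $A$ is $H^1(T,\fg_A)/(\mathrm{Aut}(A)/Z)$.
\item Along a smooth path of metrics satisfying the assumption, $M$ and $\fg$ vary in a differentiably trivial family.
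\end{enumerate}
\end{thm}

Compactness holds by Uhlenbeck's theorem, since a bubble would carry a charge of at least one. There are no obstructions, since $H^2(T,\fg_A)$ is dual to $H^0(T,\fg_A)=0$.

\section{The fourfold I: Singularities}\label{sec:sing}

From now on the metric on $T$ is generic.

\subsection{Instantons for $\SU(2)$}

\begin{lem}\label{lem:su2}
Let $0\neq u\in L/2L$.
\begin{enumerate}
\item If $\varepsilon(u)=0$, write $u=\alpha\wedge\beta$ and $\Pi_u:=\langle\alpha,\beta\rangle\subset H^1(T,\Z/2)$. The flat $\SU(2)$ instantons with flux $u$ have the quaternion group as holonomy group. They are fixed by translations and form a torsor under $H^1(T,\Z/2)/\Pi_u$.
\item If $\varepsilon(u)=1$, the $\SU(2)$ instantons with flux $u$ and charge $1/2$ form a torsor under $\tT$. Their holonomy group is $\SU(2)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) In a suitable basis of $\Lambda$, a flat instanton is given by four unit quaternions, of which the first two anticommute and all other pairs commute. Such a quadruple is conjugate to exactly one of $(i,j,\pm1,\pm1)$.

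(2) If the holonomy group were a proper subgroup, the connection would reduce to $\mathrm{U}(1)$ on a cover of degree at most two. Its curvature would give a non-zero rational anti-self-dual class. So Theorem \ref{thm:gauge} applies to all generic metrics. Since actions of compact groups are rigid, it suffices to treat one of them.

The group $\mathrm{SL}(\Lambda)$ is transitive on the classes with $\varepsilon=1$, so $u$ lifts to some $\theta\in L$ with $\theta^2=2$. Make $(T,\theta)$ a principally polarised abelian surface of Picard rank one. The flat K\"ahler metric with class $\theta$ is then generic. By Donaldson's theorem our instantons are the stable bundles with Mukai vector $(2,\theta,0)$ and fixed determinant. Without the last condition, these bundles form a torsor under $T\times\widehat T$, acting by translation and tensor product (\cite[Section 5]{Muk81}, \cite[Section 4]{Yos01}). The stabiliser of the determinant is $\{(a,\hat a): \varphi_\theta(a)+2\hat a=0\}\cong\tT$.
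\end{proof}

\subsection{Instantons for $\Spin(8)$}
Let $G=\Spin(8)$ and let $w$ be a flux whose images under the three non-trivial characters of $Z$ are $w_1,w_2,w_3$. Let $M$ be the moduli space of instantons with flux $w$ and charge $1/2$. Since $h^\vee=6$, its expected complex dimension is six.

\begin{prop}\label{prop:sing}
Every instanton in $M$ has finite automorphism group. The singular locus of $M$ consists of $40$ free $\tT$-orbits, along which $M$ is locally $\C^2\times(\C^4/\pm1)$. The group $\Hom(\Lambda,Z)$ permutes these $\tT$-orbits in ten orbits of length four.
\end{prop}

\begin{proof}
Let $g$ be a non-central automorphism of an instanton. It is parallel, so it reduces the instanton to the centraliser of an element of $G$. This is a proper connected subgroup of maximal rank. The maximal proper subsystems of $D_4$ are of types $A_3$ and $A_1^4$.

A subgroup of type $A_3$ preserves a line in one of the three representations of dimension eight, and $Z$ acts on this line by a non-trivial character. A reduction to this subgroup therefore gives, by squaring the line, an anti-self-dual line bundle on $T$ with $c_1\equiv w_i\neq0 \bmod 2$. This contradicts genericity.

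Hence the instanton reduces to a subgroup $H\cong\SU(2)^4/\pm1$ containing $g$. The representation $\mathrm{Lie}(G)/\mathrm{Lie}(H)$ is the tensor product of the four standard representations. So $Z$ is the image of the even sign changes in $\{\pm1\}^4$.

Instantons for $H$ are thus quadruples of $\SU(2)$ instantons, up to a simultaneous twist by $H^1(T,\Z/2)$. Their four fluxes form a coset of $W$, and their charges add up to $1/2$. Write the coset as $u+W$ with $u\in W^\perp$, so that $\varepsilon(u+w_i)=\varepsilon(u)+1$. If $\varepsilon(u)=0$, then by \eqref{eq:charge} three of the charges are at least $1/2$, which is impossible. Therefore $u$ is one of the ten classes of Subsection \ref{ssec:lat}. The factor with flux $u$ has charge $1/2$, and the other three are flat with non-zero fluxes $u+w_i$.

By Lemma \ref{lem:su2}, the identity component of the holonomy group is the first factor $\SU(2)$. The group $H$ is the centraliser of its element $-1$, so the reduction is canonical. The first component of $g$ is central. Hence a lift of $g$ to $\SU(2)^4$ commutes with the lifted holonomy, and the other components of $g$ are central too.

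Thus the automorphism group is the centre of $H$, in which $Z$ has index two, and Theorem \ref{thm:gauge} applies. The non-trivial element of the quotient acts as $+1$ on $\mathrm{Lie}(H)$ and as $-1$ on its complement. The $H$-instantons move in complex dimension two, which gives the local model.

For fixed $u$ the locus in question is
\[ (N\times F_1\times F_2\times F_3)/H^1(T,\Z/2), \]
where $N$ is the $\tT$-torsor and the $F_i$ are the sets of four elements from Lemma \ref{lem:su2}. As $(u+w_1)\cdot(u+w_2)=1$, the planes $\Pi_{u+w_1}$ and $\Pi_{u+w_2}$ are complementary. So $H^1(T,\Z/2)$ acts simply transitively on $F_1\times F_2$, and the locus is $N\times F_3$, a union of four free $\tT$-orbits. Twists preserve $u$, and those with values in $\langle(-1,1,1,-1)\rangle\subset Z$ are transitive on $F_3$.
\end{proof}

In particular $M$ is not empty. Let $M_0$ be a connected component of $M$ which contains $k\geq1$ of the forty singular orbits. We will see in Subsection \ref{ssec:betti} that $k=40$.

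\begin{prop}\label{prop:split}
We have $M_0\cong X\times\tT$, with $\tT$ acting on the second factor. Here $X$ is an irreducible symplectic orbifold of dimension four with $k$ singular points of type $\C^4/\pm1$.
\end{prop}

\begin{proof}
By Bochner's argument, Killing fields and harmonic $1$-forms on $M_0$ are parallel. They are invariant under the local groups, so they span spaces of real dimension at most four. The translations attain this bound. Hence the Albanese map of $M_0$ is equivariant for an isogeny $\tT\to\mathrm{Alb}(M_0)$, and its fibres are orthogonal to the orbits.

We claim that this isogeny is an isomorphism. Let $e_1,\dots,e_4$ be a basis of $\Lambda$ and let $T_i\subset T$ be the subtorus spanned by the $e_j$ with $j\neq i$. Consider the slant products $P/[T_i]\in H^1(M_0,\Q)$. A loop in the smooth locus gives a bundle on $S^1\times T_i$ whose flux is pulled back from $T_i$. By \eqref{eq:charge} its charge is an integer, so these classes are integral. For the loop of translations from $0$ to $2e_j$, the bundle is pulled back under a map $S^1\times T_i\to T$ of degree $\pm2\delta_{ij}$. Its charge is $\pm\delta_{ij}$. Hence $H^1(M_0,\Z)\to H^1(\tT,\Z)$ is onto, which proves the claim.

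We get $M_0=X\times\tT$ with $X$ a connected hyperk\"ahler orbifold. Holomorphic forms on $X$ are parallel, and those of odd degree vanish at a singular point. So $\chi(\cO_X)=2+h^{2,0}\geq3$, and \eqref{eq:RR} gives
\[ \int_X\td=\chi(\cO_X)-\frac k{32}\geq\frac74. \]

Let $\widetilde X\to X$ be a cover as in the decomposition theorem, of degree $d$. It has no torus factor, since $\int\td\ne0$. As its singularities are isolated, it is either irreducible symplectic or a product of two smooth K3 surfaces.

In the first case $7d/4\leq\int_{\widetilde X}\td\leq3$, so $d=1$ and we are done. In the second case $d\int_X\td=4$ and $d>1$. This forces $d=2$, $k=32$ and $h^{2,0}(X)=1$. The covering involution then exchanges the two factors. Such an involution fixes a surface, a contradiction.
\end{proof}

\section{The fourfold II: Cohomology}\label{sec:coh}

\subsection{The universal class}
The universal bundle on $X\times\tT\times T$ is the pull-back of its restriction to $X\times T$ under $(x,t,y)\mapsto(x,y+t)$. Since $b_1(X)=0$, the K\"unneth decomposition of $P$ on $X\times T$ is
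\[ P=\kappa\,[\mathrm{pt}_T]+P^{2,2}+P^{3,1}+\rho,\qquad P^{i,j}\in H^i(X)\otimes H^j(T),\quad\rho\in H^4(X), \]
with $\kappa=1/2$. For $h\in H^2(T)$ put $\mu(h):=\int_TP\,h\in H^2(X)$. For dual bases $(h_i)$ and $(h^i)$ of $H^2(T)$ put $\fq:=\sum_i\mu(h_i)\mu(h^i)$.

Fix a compatible complex structure on $T$, with coordinates $z_1,z_2$, and let $\Omega=dz_1\wedge dz_2$. For $\xi\in H^i(T,\cO_T)$ define
\[ B(\xi):=p_*(P\cup\xi\cup\Omega)\in H^i(M_0,\Omega^2_{M_0}). \]
The following extends Mukai's description of the symplectic form (\cite{Muk84}, \cite[Chapter 10]{HL10}).

\begin{lem}\label{lem:mult}
The form $B(1)$ is symplectic. Define $\Phi(\xi)\in H^i(M_0,\mathcal{E}nd\,\cT_{M_0})$ by $B(\xi)=B(1)(\Phi(\xi)\,\cdot\,,\cdot)$. Then $\Phi(\xi\xi')=\Phi(\xi)\Phi(\xi')$ for $\xi,\xi'\in H^1(T,\cO_T)$.
\end{lem}

\begin{proof}
The class $P$ is a constant multiple of $\langle a,a\rangle$, where $a\in H^1(\fg\otimes\Omega^1_{M_0\times T})$ is the Atiyah class. After multiplication by $\Omega$ only the component $p^*\cT_{M_0}\to\fg[1]$ of $a$ contributes. This component is adjoint to the Kodaira--Spencer isomorphism $\cT_{M_0}\cong Rp_*\fg[1]$.

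Under this isomorphism, and up to one common constant, $B(1)$ is the Serre duality pairing and $B(\xi)$ is the same pairing with one argument multiplied by $\xi$. So $B(1)$ is non-degenerate, and $\Phi(\xi)$ is the action of $\xi$ on $Rp_*\fg[1]$, up to a sign depending only on $i$. Therefore $\Phi(\xi\xi')=\pm\Phi(\xi)\Phi(\xi')$.

To find the sign, restrict to $\{x\}\times\tT$. There $P$ is $\kappa$ times the class of $\{y+t=0\}$. The off-diagonal blocks of $\Phi(\xi)$ vanish there, because $H^{1,0}(X)=0$. On $\cT_{\tT}$ it acts as the scalar $(-1)^i\xi\in H^i(\tT,\cO)$. So the sign is $+$.
\end{proof}

In particular $\sigma:=\mu(\Omega)$ is the symplectic form of $X$, and $\int_X\mu(\Omega)^4=0$. By Theorem \ref{thm:gauge}(3) this vanishing holds for the periods $\Omega$ of all generic metrics. These are Zariski dense in the quadric $h^2=0$. Hence $q\circ\mu$ is a multiple of the intersection form, and the multiple is positive since $q(\sigma+\bar\sigma)>0$. We scale $q$ so that
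\[ q(\mu(h))=h^2. \]
Polarising the first formula of Theorem \ref{thm:fujiki}, we obtain
\begin{equation}\label{eq:q}
\int_X\fq\,\alpha^2=\begin{cases}8c_X\,q(\alpha)&\text{if }\alpha\in\mathrm{im}\,\mu,\\ 6c_X\,q(\alpha)&\text{if }\alpha\perp\mathrm{im}\,\mu,\end{cases}\qquad\quad\int_X\fq^2=48c_X.
\end{equation}

\begin{prop}\label{prop:rho}
We have $\fq=4\kappa\rho=2\rho$.
\end{prop}

\begin{proof}
Put $\xi_j=d\bar z_j$. We restrict the identity
\[ 2\Phi(\xi_1\xi_2)=\Phi(\xi_1)\Phi(\xi_2)-\Phi(\xi_2)\Phi(\xi_1) \]
to $X\times\{0\}$, where $\cT_{M_0}=\cT_X\oplus\cO_X^2$, and take its $\cT_X$-block. The blocks are read off from the K\"unneth decomposition of $P$, pulled back by $(x,t,y)\mapsto(x,y+t)$:
\begin{itemize}
\item $B(1)=\sigma+\kappa\,dt_1\wedge dt_2$.
\item The $\Omega^2_X$-component of $B(\xi_1\xi_2)$ is $\rho\int_T\xi_1\xi_2\Omega$.
\item The mixed component of $B(\xi_j)$ is $\pm\big(\mu(\xi_jdz_1)\wedge dt_2-\mu(\xi_jdz_2)\wedge dt_1\big)$, with a universal sign.
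\item The $\cT_X$-block $\psi_j$ of $\Phi(\xi_j)$ is self-adjoint for $\sigma$. It is trace free, because $H^1(X,\cO_X)=0$.
\end{itemize}

A trace free self-adjoint endomorphism of a symplectic vector space of dimension four has scalar square, by the Cayley--Hamilton theorem for the Pfaffian. So the anticommutator of two of them is a scalar. The classes $\psi_j$ have degree one, so on Dolbeault representatives $\psi_1\psi_2-\psi_2\psi_1$ is given by anticommutators. It therefore lies in $H^2(X,\cO_X)\cdot\mathrm{id}=\C\bar\sigma\cdot\mathrm{id}$.

The mixed components contribute a universal multiple of
\[ \kappa^{-1}\big(\mu(\xi_1dz_1)\mu(\xi_2dz_2)-\mu(\xi_1dz_2)\mu(\xi_2dz_1)\big). \]
Modulo $\sigma\bar\sigma$, this is a universal multiple of $\kappa^{-1}\fq\int_T\xi_1\xi_2\Omega$. We conclude that
\[ \rho-\lambda\kappa^{-1}\fq\in\C\,\sigma\bar\sigma \]
for a universal constant $\lambda$.

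The left hand side does not depend on the complex structure. Let $\omega_I,\omega_J,\omega_K$ be the three K\"ahler classes of $T$. For the complex structures $I$ and $J$, the class $\sigma\bar\sigma$ is proportional to $\mu(\omega_J)^2+\mu(\omega_K)^2$ and to $\mu(\omega_I)^2+\mu(\omega_K)^2$ respectively. These two classes are linearly independent by the Fujiki relation. Hence $\rho=\lambda\kappa^{-1}\fq$.

We find $\lambda$ on a model. Replace $M_0$ by $T^3$ and $P$ by $\sum_{i=1}^3[\,y+y_i=0\,]$, so that $\kappa=3$. Replace $X$ by $\{y_1+y_2+y_3=0\}$. Here $\Phi(\xi)$ is diagonal, with entries the pull-backs of $\xi$ under the maps $-y_i$, so $\Phi$ is multiplicative. The traces of the $\psi_j$ and the component $P^{1,3}$ vanish. The $\mathfrak{S}_3$-invariant part of $H^2(X,\cO_X)$ is $\C\bar\sigma$.

The class $\mu(h)$ is $A_2\otimes h$, so that $\int\mu(h)^4=54(h^2)^2$. This is a Fujiki relation with constant $18$. The argument above therefore applies to the model, and $\int\fq\,\mu(h)^2=144h^2$. On the other hand $\rho=\sum_i[\,y_i=0\,]$, and $\mu(h)$ restricts to $2h$ on each of these three tori. So $\int\rho\,\mu(h)^2=12h^2$, and $\lambda=1/4$.
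\end{proof}

\subsection{Betti numbers}\label{ssec:betti}

\begin{prop}\label{prop:c2}
We have $c_2(X)=3\fq$. The map $\mu$ is an isomorphism and $C_X=24c_X$.
\end{prop}

\begin{proof}
The sum of the fourth powers of the roots of $D_4$ is $12(\sum x_i^2)^2$. So $\ch_4(\fg)=2P^2$. By Theorem \ref{thm:gauge}(2), Grothendieck--Riemann--Roch and Proposition \ref{prop:rho},
\[ c_2(X)=-\ch_2(\cT_{M_0}|_X)=\int_T\ch_4(\fg)=2(2\kappa\rho+\fq)=3\fq. \]
By \eqref{eq:q}, the ratio of $\int c_2\alpha^2$ to $q(\alpha)$ is $24c_X$ on the image of $\mu$ and $18c_X$ on its orthogonal complement, which is negative definite. This ratio is constant by Theorem \ref{thm:fujiki}. So the complement is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
We have $b_2=6$, and $\mu$ is a Hodge isometry. From \eqref{eq:q} and Theorem \ref{thm:fujiki} we get
\[ \int c_2^2=432c_X,\qquad \int c_4=36c_X,\qquad \int\td=\int\frac{3c_2^2-c_4}{720}=\frac74c_X. \]
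Serre duality and $\cT_X\cong\Omega^1_X$ give $h^{1,3}=h^{1,1}=4$. They also give a non-degenerate alternating form on $H^2(X,\Omega^1_X)$, so $h^{1,2}$ is even. Since $\int\ch(\Omega^1_X)\,\td=\int(4\,\td-c_4/6)$, formula \eqref{eq:RR} for $\cO_X$ and $\Omega^1_X$ reads
\[ 3=\frac74c_X+\frac k{32},\qquad h^{1,2}-8=c_X-\frac k8. \]
Eliminating $c_X$, we obtain $k=68-7h^{1,2}$. As $1\le k\leq40$ and $h^{1,2}$ is even, $k\in\{12,26,40\}$.

This applies to every component of $M$ which meets the singular locus, and the values of $k$ add up to $40$. No sum of the numbers $12$ and $26$ equals $40$. So there is a single such component, and
\[ k=40,\qquad h^{1,2}=4,\qquad c_X=1. \]
Thus $b_3=8$. Finally $\chi_{\mathrm{top}}(X)=36+20=56$, which gives $b_4=58$.
\end{proof}

We compare the invariants of $X$ with those of a generalised Kummer fourfold.

\begin{center}
\renewcommand{\arraystretch}{1.4}
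\begin{tabular}{|c|c|c|c|c|c|c|}\hline
 & singular points & $b_2$ & $b_3$ & $b_4$ & $\int c_2^2$ & $\int c_4$\\\hline\hline
Kummer type & $0$ & $7$ & $8$ & $108$ & $756$ & $108$\\\hline
$X$ & $40$ & $6$ & $8$ & $58$ & $432$ & $36$\\\hline
\end{tabular}
\end{center}

\section{Symplectic quotients}\label{sec:quot}

Let $X'$ be a K\"ahler locally trivial deformation of $X$. It is diffeomorphic to $X$ as an orbifold. Using $\mu$ and $q$, we identify both $H^2(X',\Q)$ and $H_2(X',\Q)$ with $L\otimes\Q$.

\subsection{Curves and divisors}

\begin{lem}\label{lem:sphere}
The class of a $2$-sphere in $X'_{\reg}$ is $v/2$, where $v\in L$ and $v\bmod2$ lies in $W$. No such $v$ has square $-4$, and no two such vectors of square $-2$ are orthogonal.
\end{lem}

\begin{proof}
We may take $X'=X$. The universal bundle on $S^2\times T$ has flux $(w_1+s_1,w_2+s_2)$ with $s_i\in H^2(S^2,\Z/2)=\Z/2$. Let $\Sigma\subset T$ be a coordinate $2$-torus. By \eqref{eq:charge}, the charge on $S^2\times\Sigma$ is $\frac12(s_1w_2+s_2w_1)\cdot\Sigma$ modulo $\Z$. This charge is the value of $\mu([\Sigma])$ on the sphere, which proves the first claim.

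It follows that either $v\in2L$ and $8\mid v^2$, or $v^2\equiv2\bmod4$. Two orthogonal such vectors $v,v'$ of square $-2$ would have the same image in $W$. Then $(v-v')/2\in L$ would have square $-1$, but $L$ is even.
\end{proof}

\begin{lem}\label{lem:even}
For every Weil divisor $E$ on $X'$, the number $q(E)$ is an even integer.
\end{lem}

\begin{proof}
Let $j$ be the number of points at which $E$ is not Cartier. These are the singular points on whose link the class $c_1(E)\in H^2(X_{\reg},\Z)$ is non-zero.

The group $\Hom(\Lambda,Z)$ acts on $X=M_0/\tT$. Twisting does not change the adjoint bundle, so it preserves $P$ and acts trivially on $H^2(X,\Q)=\mathrm{im}\,\mu$. As $X_{\reg}$ is simply connected, $H^2(X_{\reg},\Z)$ is torsion free, so the action on it is trivial as well. By Proposition \ref{prop:sing}, $j$ is therefore divisible by $4$.

Now \eqref{eq:RR} gives
\[ \chi(\cO(E))=\frac{q(E)^2}8+q(E)+3-\frac j{16}. \]
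Thus the rational number $q(E)$ satisfies $q(E)^2+8q(E)\in2\Z$, and the claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm:noquot}}
Suppose that $f\colon X'\to Y/\Gamma$ is a bimeromorphic morphism. The symplectic form of $Y/\Gamma$ pulls back to that of $X'$, so $f$ is crepant.

\smallskip
\emph{Step 1: The manifold $Y$.} Take a split \'etale cover of $Y$ and its Galois closure over $Y/\Gamma$. This lets us assume that $Y$ is a product of a torus and irreducible symplectic manifolds. There is only one invariant holomorphic $2$-form up to scalars. So $Y$ is a torus, or a product of two K3 surfaces which $\Gamma$ exchanges, or an irreducible symplectic fourfold. Fix an invariant K\"ahler class $h$ and put
\[ I:=3\Big(\int_Yc_2h^2\Big)^2\Big/\int_Yh^4. \]

In the first case $I=0$, and in the second $I=1152$. In the third, Theorem \ref{thm:fujiki} and $\int\td=3$ give $I=1008-\chi_{\mathrm{top}}(Y)/3$. By \cite{Gua01}, the number $\chi_{\mathrm{top}}(Y)=48+12b_2-3b_3$ is a multiple of $12$ between $-120$ and $324$, and it equals $324$ only for $b_2=23$. In all cases,
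\begin{equation}\label{eq:I}
I=0\qquad\text{or}\qquad I\in4\Z\cap[900,1152],
\end{equation}
and $I=900$ only if $Y$ is irreducible symplectic with $b_2=23$.

\smallskip
\emph{Step 2: The exceptional divisors.} We also write $h$ for the induced class on $X'$. Let $E$ be a prime divisor contracted by $f$. By the Fujiki relation it is orthogonal to $f^*H^2(Y/\Gamma)$, which contains a positive definite space of dimension three. So $q(E)<0$ and $\int E^2h^2=q(E)q(h)\neq0$. Hence $F:=f(E)$ is a surface.

Since $f$ is crepant, $F$ lies in the singular locus of $Y/\Gamma$. Over a general point of each singular surface, $f$ is the minimal resolution of a transversal Du Val singularity. The divisors over $F$ correspond to the monodromy orbits on the nodes of its Dynkin diagram. All these divisors are linearly independent and $b_2(X')=6$, so there are at most three in total.

Define $a_F$ by $\int_Fh^2=a_Fq(h)$. Let $E$ correspond to an orbit of $m$ rational curves $R_1,\dots,R_m$, and put $n:=-(\sum R_i)^2$, computed in the transversal surface. Then $n=2m$, unless the orbit consists of two adjacent nodes, in which case $n=m=2$. For every $\alpha\in H^2(X')$ we have
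\[ q(\alpha,E)\,q(h)=\int\alpha Eh^2=m\,(\alpha\cdot R_1)\,a_F\,q(h). \]
Thus $R_1=E/(ma_F)$ and $q(E)=-na_F$.

The curve $R_1$ lies in the smooth locus, so we can write $R_1=v/2$ as in Lemma \ref{lem:sphere}. Then $q(E)\,v^2=4n^2/m^2$. By Lemmas \ref{lem:sphere} and \ref{lem:even}, the only possibilities are
\[ (q(E),v^2)=\begin{cases}(-2,-8)\text{ or }(-8,-2)&\text{if }n=2m,\\ (-2,-2)&\text{if }n=m.\end{cases} \]

Every diagram has an orbit with $n=2$, namely a fixed node or a pair of adjacent nodes. An orbit with $n=4$ or $6$ would give two values of $q(E)$ with ratio $2$ or $3$, which is impossible. So $n=2$ for all orbits, and $a_F\in\{1,4\}$. Each singular surface is therefore of type $A_1$, $A_2$ or $A_3$ with trivial monodromy, or of type $A_2$ with non-trivial monodromy.

Divisors over different surfaces are orthogonal. By Lemma \ref{lem:sphere}, at most one surface has $v^2=-2$, and it is not of type $A_3$. In other words, at most one surface has $a_F=4$ or non-trivial monodromy.

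Let $\Gamma_0\subset\Gamma$ be generated by the elements which fix a surface pointwise. No divisor is contracted to a point, so $Y/\Gamma_0\to Y/\Gamma$ induces a cover of $X'$ which is \'etale in codimension one. As $X'_{\reg}$ is simply connected, $\Gamma_0=\Gamma$.

\smallskip
\emph{Step 3: The second Chern class.} The difference between $f_*c_2(X')$ and the orbifold class $c_2(Y/\Gamma)$ is supported on the singular locus. The coefficient of a surface of type $A_r$ is computed on a transversal slice. It is the Euler number $r+1$ of the resolution minus the orbifold Euler number $1/(r+1)$. Since $c_X=1$ and $C_X=24$, we obtain
\[ I=|\Gamma|\,\gamma^2,\qquad \gamma:=24-\frac32\sum_{A_1}a_F-\frac83\sum_{A_2}a_F-\frac{15}4\sum_{A_3}a_F. \]
Step 2 gives $\gamma\geq24-\frac{32}3-\frac32=\frac{71}6$. In particular $I\neq0$. We compare the remaining cases with \eqref{eq:I}.
\begin{itemize}
\item Suppose that type $A_2$ occurs. It occurs at most twice and $a_F\equiv1\bmod3$, so $6\gamma$ is an integer prime to $3$. As $I$ is an integer, $9$ divides $|\Gamma|$. Then $I\geq9\,(71/6)^2>1152$.
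\item Suppose that type $A_3$ occurs. Then $\gamma=81/4$ and $|\Gamma|\geq4$, so $I>1152$.
\item Suppose that there is no singular surface. Then $\Gamma=\Gamma_0$ is trivial and $I=576$.
\item Suppose that only type $A_1$ occurs. Then $|\Gamma|$ is even and
\[ \gamma\in\{\tfrac{45}2,\ 21,\ \tfrac{39}2,\ 18,\ \tfrac{33}2,\ 15\}. \]
The only solution of \eqref{eq:I} is $|\Gamma|=4$, $\gamma=15$, $I=900$.
\end{itemize}

In this last case $Y$ is irreducible symplectic with $b_2=23$. There are three exceptional divisors, so $H^2(Y,\Q)^\Gamma$ has dimension three. The group $\Gamma$ is generated by involutions, so $\Gamma\cong(\Z/2)^2$. By a theorem of Camere (\cite{Cam12}), a symplectic involution of an irreducible symplectic fourfold with $b_2=23$ has trace $-3$, $3$ or $5$ on $H^{1,1}$. Its trace on $H^2$ is thus at least $-1$. Therefore $\dim H^2(Y,\Q)^\Gamma\geq(23-3)/4=5$, a contradiction. \qed

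\begin{thebibliography}{BGMM25}

\bibitem[AHS78]{AHS78} M.~Atiyah, N.~Hitchin, I.~Singer, \emph{Self-duality in four-dimensional Riemannian geometry}, Proc. Roy. Soc. London Ser. A 362 (1978).

\bibitem[BS22]{BS22} T.~Beckmann, J.~Song, \emph{Second Chern class and Fujiki constants of hyperk\"ahler manifolds}, arXiv:2201.07767.

\bibitem[BGMM25]{BGMM25} V.~Bertini, A.~Grossi, M.~Mauri, E.~Mazzon, \emph{Terminalizations of quotients of compact hyperk\"ahler manifolds by induced symplectic automorphisms}, \'Epijournal G\'eom. Alg\'ebrique 9 (2025), Art.~14.

\bibitem[BMT92]{BMT92} P.~Braam, A.~Maciocia, A.~Todorov, \emph{Instanton moduli as a novel map from tori to K3-surfaces}, Invent. Math. 108 (1992).

\bibitem[BDL01]{BDL01} J.~Bryan, R.~Donagi, N.~C.~Leung, \emph{$G$-bundles on Abelian surfaces, hyperk\"ahler manifolds, and stringy Hodge numbers}, Turkish J. Math. 25 (2001).

\bibitem[Cam12]{Cam12} C.~Camere, \emph{Symplectic involutions of holomorphic symplectic four-folds}, Bull. Lond. Math. Soc. 44 (2012).

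\bibitem[Cmp04]{Cmp04} F.~Campana, \emph{Orbifoldes \`a premi\`ere classe de Chern nulle}, The Fano Conference, Univ. Torino, 2004.

\bibitem[DK90]{DK90} S.~Donaldson, P.~Kronheimer, \emph{The geometry of four-manifolds}, Oxford University Press, 1990.

\bibitem[DKPW26]{DKPW26} M.~Donten-Bury, G.~Kapustka, B.~Piroddi, T.~Wawak, \emph{A symplectic fourfold}, arXiv:2604.06851.

\bibitem[FM21]{FM21} L.~Fu, G.~Menet, \emph{On the Betti numbers of compact holomorphic symplectic orbifolds of dimension four}, Math. Z. 299 (2021).

\bibitem[Fuj83]{Fuj83} A.~Fujiki, \emph{On primitively symplectic compact K\"ahler V-manifolds of dimension four}, Progr. Math. 39, Birkh\"auser, 1983.

\bibitem[Gua01]{Gua01} D.~Guan, \emph{On the Betti numbers of irreducible compact hyperk\"ahler manifolds of complex dimension four}, Math. Res. Lett. 8 (2001).

\bibitem[tH79]{tH79} G.~'t~Hooft, \emph{A property of electric and magnetic flux in non-abelian gauge theories}, Nuclear Phys. B 153 (1979).

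\bibitem[HL10]{HL10} D.~Huybrechts, M.~Lehn, \emph{The geometry of moduli spaces of sheaves}, 2nd ed., Cambridge University Press, 2010.

\bibitem[Ito88]{Ito88} M.~Itoh, \emph{Geometry of anti-self-dual connections and Kuranishi map}, J. Math. Soc. Japan 40 (1988).

\bibitem[Kaw79]{Kaw79} T.~Kawasaki, \emph{The Riemann--Roch theorem for complex V-manifolds}, Osaka J. Math. 16 (1979).

\bibitem[KS26]{KS26} X.~Kong, J.~Sawon, \emph{On the Arbarello--Sacc\`a--Ferretti system in dimension four}, arXiv:2611.35359.

\bibitem[MT07]{MT07} D.~Markushevich, A.~Tikhomirov, \emph{New symplectic V-manifolds of dimension four via the relative compactified Prymian}, Internat. J. Math. 18 (2007).

\bibitem[Maz26]{Maz26} E.~Mazzon, \emph{Terminalizations of quotients of Fano varieties of lines on cubic fourfolds}, arXiv:2602.16492.

\bibitem[Men20]{Men20} G.~Menet, \emph{Global Torelli theorem for irreducible symplectic orbifolds}, J. Math. Pures Appl. 137 (2020).

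\bibitem[Men22]{Men22} G.~Menet, \emph{Thirty-three deformation classes of compact hyperk\"ahler orbifolds}, arXiv:2211.14524.

\bibitem[MTW]{MTW} G.~Mongardi, K.~Tari, M.~Wandel, \emph{Automorphisms of generalised Kummer fourfolds}, arXiv preprint, December 2015.

\bibitem[Muk81]{Muk81} S.~Mukai, \emph{Duality between $D(X)$ and $D(\hat X)$ with its application to Picard sheaves}, Nagoya Math. J. 81 (1981).

\bibitem[Muk84]{Muk84} S.~Mukai, \emph{Symplectic structure of the moduli space of sheaves on an abelian or K3 surface}, Invent. Math. 77 (1984).

\bibitem[RS88]{RS88} A.~Ramanathan, S.~Subramanian, \emph{Einstein--Hermitian connections on principal bundles and stability}, J. Reine Angew. Math. 390 (1988).

\bibitem[Yos01]{Yos01} K.~Yoshioka, \emph{Moduli spaces of stable sheaves on abelian surfaces}, Math. Ann. 321 (2001).

\end{thebibliography}

\end{document}
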